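\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Lh}{\mathcal{L}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\tE}{\widetilde{\Eh}}
\newcommand{\uE}{\underline{\Eh}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
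\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pol}{\mathit{pol}}
\newcommand{\DA}{\mathit{DA}}
\newcommand{\ende}{\hspace*{\fill} q.e.d.}
\theoremstyle{definition}
\newtheorem{punkt}{\hspace{-0.35em}}[section]

\begin{document}

\begin{center}
{\Large\sc The Elliptic Zagier Conjecture\\[2mm] in Arbitrary Weight}\footnotemark
\footnotetext{Math.\ Subj.\ Classification numbers: 11 G 55, 19 F 27 (11 G 16, 14 F 42, 14 H 52).}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

Let $\Eh$ be an elliptic curve over a regular scheme $B$, and $\Hh$ the motive of its first homology. The elliptic analogue of Zagier's conjecture, formulated by Wildeshaus in \cite{W1}, predicts that elements of
\[
\HH_k(\Eh) := \Ext^1(\Q(0),\Sym^{k-2}\Hh(1)) = H^{k-1}_{\Mh}(\Eh^{(k-2)},\Q(k-1))^{\sgn}
\]
can be built from sections of $\Eh$ which need not be torsion. Here $\Eh^{(n)}$ is the kernel of the summation map $\Eh^{n+1}\to\Eh$, with its action of the symmetric group.

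The recipe is inductive. Let $\tE$ be the complement of the zero section, and $\Lh$ the $\Q$-vector space with basis $\{s\}$, $s\in\tE(B)$. Its first quotient $\Lh_1$ is its image in $\Eh(B)\otimes\Q$. Once the quotient $\Lh_{k-1}$ is known, one forms
\[
d_k:\Lh\longrightarrow\Lh_{k-1}\otimes\Eh(B)\;,\quad \{s\}\longmapsto\{s\}_{k-1}\otimes s\;.
\]
One then asks for a homomorphism
\[
\varphi_k:\ker(d_k)\longrightarrow\HH_k(\Eh)
\]
whose regulator is given by Kronecker double series, and continues with $\Lh_k:=\Lh/\ker(\varphi_k)$. The existence of the $\varphi_k$, the regulator formula, and a criterion for integrality make up the {\it weak version} of the conjecture.

The step $k=2$ is the main result, Theorem 3.2, of \cite{W2}. Over a field, Goncharov and Levin \cite{GL} settle the step $k=3$, including surjectivity when the field is algebraically closed. In \cite{W3}, Wildeshaus works over bases on which distinct sections never meet. He constructs $\varphi_3$, and he shows that all the $\varphi_k$ exist if an elliptic analogue of the Beilinson--Soul\'e vanishing conjecture holds. The integrality criterion is left open there. For the classical polylogarithm over number fields, the vanishing needed by de Jeu \cite{J} is supplied by Borel's theorem. No such theorem is available for elliptic curves, even over $\Q$. Goncharov \cite{G} has proposed different complexes in all weights, defined by convolution of divisors; we make no comparison with these.

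The main result of this article, Theorem \ref{main}, constructs $\varphi_k$ {\it for every $k$, without any vanishing hypothesis}, and with no condition on the sections. The maps are norm compatible and commute with finite \'etale base change. We compute their regulators at infinite and at finite places, and deduce the integrality criterion. In particular, we obtain the weak version in all weights for all elliptic curves over number fields, compatibly with field embeddings and isogenies.

The proof has three steps.

1. We write the motivic polylogarithm at a section $s$ as a cocycle of a complex whose differential is deformed by multiplication with $s$. The construction of the class is a variant of the eigenvalue argument of Beilinson and Levin \cite{BL}; see also \cite{HK}.

2. The groups which are conjectured to vanish measure the ambiguity in the choice of null-homotopies. We remove the need for such choices. We fix a complement to the coboundaries, and move all the polylogarithmic cocycles into it. A linear combination of them which is zero in cohomology is then zero as a cochain, and the induction can proceed. Choosing such complements is a familiar device in rational homotopy theory (cmp.\ \cite{Su}). The point here is that it respects the deformed differentials, and can be done equivariantly for Galois groups and isogenies.

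3. The regulators do not depend on these choices. We determine them from norm compatibility, together with a differential equation at infinite places and a monodromy computation at finite places. The Hodge realization of the polylogarithm is known (\cite{BL}, section 3), and so is the occurrence of Bernoulli polynomials for torsion points \cite{SS}.

Let us say what is not proved. For $k\ge4$, our $\varphi_k$ depend on choices. We do not obtain compatibility with {\it arbitrary} base change, such as specialization to a fibre, except in the weaker form \ref{main} f). Both defects disappear if the vanishing conjecture holds; that conjecture remains open. We also say nothing about surjectivity of $\varphi_k$.

The article is organized as follows. Section 1 characterizes the Kronecker double series. Section 2 contains the algebra behind step 2, and is independent of the rest. In section 3, we state the main result and construct the polylogarithm. Section 4 defines the $\varphi_k$. Sections 5 and 6 treat the regulators, and section 7 completes the proof.

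\medskip
{\bf Notation:} A {\it base} is a connected, separated, regular noetherian scheme of finite dimension on which some prime number is invertible. We write $v^{[j]}:=v^j/j!$, and $B_k(X)$ for the Bernoulli polynomials. The symbol $\pm$ stands for a sign depending only on the weight and on conventions.

\section{The Kronecker double series}

\begin{punkt}\label{11}
Let $\Gamma\subset\C$ be a lattice of covolume $A$, and put $E:=\C/\Gamma$, $c:=\pi/A$, $H:=\Gamma\otimes\R$. Let $x$ and $y=\overline{x}$ be the basis of $H_\C$ in which $\gamma\in\Gamma$ reads $\gamma x+\overline{\gamma}y$. The Hodge types of $x$ and $y$ are $(-1,0)$ and $(0,-1)$. The characters of $E$ are
\[
\chi_\gamma(z):=\exp(c(z\overline{\gamma}-\overline{z}\gamma))\;,\quad\gamma\in\Gamma\;.
\]
{\bf Definition:} For $k\ge2$, the {\it Kronecker double series} of weight $k$ is
\[
G_k:=\frac{1}{2c^{k-1}}\sum_{m+n=k-2}(-1)^mx^my^n\sum_{\gamma\neq0}\frac{\chi_\gamma}{\overline{\gamma}^{\,m+1}\gamma^{n+1}}\;.
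\]
It takes values in $\Sym^{k-2}H$. For $k=2$, the sum is taken as a distribution. By Kronecker's second limit formula, $G_2$ is the local N\'eron height.
\end{punkt}

\begin{punkt}\label{12}
{\bf Lemma:} Let $g=g_0+\ldots+g_n$ be a smooth function on $E-\{0\}$, where $g_j$ takes values in $\Sym^jH_\C$. Assume

i) $(\partial_{\overline z}+y)(\partial_z+x)g=-1$ modulo terms of degree $>n$,

ii) $g_j(2z)=2^j\sum_{2t=0}g_j(z+t)$ whenever $2z\neq0$.

Then $g_j=-\frac{2}{c}G_{j+2}$ for all $j\le n$.

{\bf Proof:} The series $\sum_j-\frac2cG_{j+2}$ is the expansion of
\[
\sum_{\gamma\ne0}\frac{\chi_\gamma}{(c\overline{\gamma}+x)(y-c\gamma)}\;.
\]
The operator in i) maps it to $\sum_{\gamma\ne0}\chi_\gamma=A\delta_0-1$. So it satisfies i) away from $0$, and is smooth there by elliptic regularity. Summation over $2$-torsion keeps only the terms with $\gamma\in2\Gamma$, which gives ii).

Given two solutions which agree in degrees $<j$, let $u$ be a coefficient of degree $j$ of their difference. By i), $u$ is harmonic on $E-\{0\}$. By ii), we have $|u(z)|\le|u(2z)|+\mathrm{const}$ for small $z$, so that $u=O(\log|z|^{-1})$. Near $0$, $u$ is therefore a multiple of $\log|z|$ plus a harmonic function. The multiple is zero by Stokes' theorem. Hence $u$ is constant, and ii) reads $u=2^{j+2}u$. \ende
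\end{punkt}

\section{Twisted complexes}

\begin{punkt}\label{21}
Let $V$ be a $\Q$-vector space.

{\bf Definition:} A {\it $V$-complex} is a family $(M_k,d)_{k\ge0}$ of cochain complexes of $\Q$-vector spaces, together with maps $v:M_k^i\to M_{k+1}^{i+1}$ depending linearly on $v\in V$, such that $dv+vd=0$ and $v^2=0$.

We attach two kinds of complexes to it. For $v\in V$, let
\[
P_k(v):=\Big(\bigoplus_{j\le k}M_j\,,\;d+v\Big)\;,\qquad Y(v):=\varprojlim_kH^0(P_k(v))\;,
\]
where the action of $v$ on the last summand is omitted. Furthermore, let
\[
C_k:=\bigoplus_{j=0}^kM_{k-j}\otimes\Sym^jV\;,\qquad D(m\otimes v^{[j]}):=dm\otimes v^{[j]}+vm\otimes v^{[j-1]}\;,
\]
with $v^{[-1]}:=0$. There are morphisms of complexes
\begin{align*}
\theta_v&:P_k(v)\longrightarrow C_k\;, & (m_j)_j&\longmapsto\textstyle\sum_jm_{k-j}\otimes v^{[j]}\;,\\
\delta&:C_k\longrightarrow C_{k-1}\otimes V\;, & m\otimes v^{[j]}&\longmapsto m\otimes v^{[j-1]}\otimes v\;.
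\end{align*}
A polynomial with vanishing derivatives is constant, so the kernel of $\delta$ is the subcomplex $M_k$ of $C_k$.
\end{punkt}

\begin{punkt}\label{22}
{\bf Definition:} A {\it gauge} is a family of subspaces $N_k\subset M_k^0$ such that $M_k^0=N_k\oplus dM_k^{-1}$. Given a gauge, put
\[
Z(v):=\Big\{(p_k)\in\prod_kN_k\;\Big|\;dp_k+vp_{k-1}=0\text{ for all }k\Big\}\;,\quad p_{-1}:=0\;.
\]
{\bf Lemma:} The natural map $Z(v)\to Y(v)$ is surjective. It is bijective for $v=0$.

{\bf Proof:} The maps $P_k(v)\to P_{k-1}(v)$ are surjective. By the Milnor sequence, any element of $Y(v)$ is therefore represented by a cocycle $(m_k)\in\prod_kM_k^0$ for $d+v$. Put $h_{-1}:=0$, and choose $h_k\in M_k^{-1}$ inductively such that
\[
p_k:=m_k+vh_{k-1}+dh_k\in N_k\;.
\]
Then $(p_k)$ is a cocycle cohomologous to $(m_k)$. The last claim holds because $N_k\cap\ker(d)$ maps isomorphically to $H^0(M_k)$. \ende
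\end{punkt}

\begin{punkt}\label{23}
Fix a gauge. Let $\Sigma$ be a set, and assume given, for each $s\in\Sigma$, elements $\overline{s}\in V$ and $p(s)\in Z(\overline{s})$. Define cocycles
\[
\{s\}_k:=\theta_{\overline s}(p(s))=\sum_jp_{k-j}(s)\otimes\overline{s}^{\,[j]}\in C_k^0\;,
\]
and let $\Lh_k$ be their span. For $S=\sum n_s\{s\}\in\Q[\Sigma]$, write $S_k:=\sum n_s\{s\}_k$ and
\[
d_kS:=\sum n_s\{s\}_{k-1}\otimes\overline{s}\in\Lh_{k-1}\otimes V\;.
\]
{\bf Proposition:} If $d_kS=0$, then $S_k$ is a cocycle of $M_k$. Its class $\varphi_k(S)\in H^0(M_k)$ is zero if and only if $S_k=0$. Consequently,
\[
\Lh_k=\Q[\Sigma]/\ker(\varphi_k)\;.
\]
{\bf Proof:} We have $\delta S_k=d_kS$. If this vanishes, then $S_k\in M_k$, hence $S_k=\sum n_sp_k(s)\in N_k$. But $N_k$ contains no non-zero coboundary. Finally, $S_k=0$ implies $d_kS=\delta S_k=0$. \ende
\end{punkt}

\begin{punkt}\label{24}
Let $[S]_k\in H^0(C_k)$ be the class of $S_k$. It depends only on the images of the $p(s)$ in $Y(\overline s)$. If $d_kS=0$, then it is the image of $\varphi_k(S)$. Thus $\varphi_k(S)$ is determined by $[S]_k$ modulo
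\[
J_k:=\ker\big(H^0(M_k)\longrightarrow H^0(C_k)\big)\;.
\]
The quotient $C_k/M_k$ is a successive extension of the $M_j\otimes\Sym^{k-j}V$, $j<k$. Hence $J_k=0$ if $H^{-1}(M_j)=0$ for all $j<k$.
\end{punkt}

\section{The motivic polylogarithm}

\begin{punkt}\label{31}
For a base $B$, let $\DA(B)$ be the triangulated category of \'etale motives with rational coefficients (\cite{A}, \cite{CD}). By a {\it sheaf} on $B$, we mean an \'etale sheaf of $\Q$-vector spaces on the category of smooth $B$-schemes. There is a tensor functor from bounded complexes of sheaves to $\DA(B)$, which maps short exact sequences to exact triangles. For such a complex, or for an object of $\DA(B)$, put
\[
H^i(B,X):=\Hom_{\DA(B)}(\Q,X[i])\;.
\]
Let $\pi:\Eh\to B$ be an elliptic curve, and $\uE$ the sheaf $\Eh\otimes\Q$. We use the following facts (\cite{AHP}, Proposition 2.7 and Theorem 3.3, and Poincar\'e duality).

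(A) The image of $\uE$ in $\DA(B)$ is compatible with arbitrary base change.

(B) The motive of $\Eh$ is $\Q\oplus\uE\oplus\Sym^2\uE$, functorially for homomorphisms, and $\Sym^j\uE=0$ in $\DA(B)$ for $j\ge3$.

(C) The fundamental class identifies $\Q(1)[2]$ with $\Sym^2\uE$. An isogeny acts on it by its degree.

Put $\Hh:=\uE[-1]$, so that $\Sym^n\Hh=\Lambda^n\uE[-n]$. Let
\[
\HH_k(\Eh):=H^1(B,\Sym^{k-2}\Hh(1))\;,\quad k\ge2\;.
\]
This is the group of the introduction. An isogeny $\psi$ acts on it by $\psi_*:=\Sym^{k-2}\psi$.

We need two regulators. For a point $b:\Spec\C\to B$, let $H:=H_1(\Eh_b(\C),\R)$. The Hodge realization gives
\[
r_b:\HH_k(\Eh)\longrightarrow\Ext^1_{MHS_\R}(\R(0),\Sym^{k-2}H(1))=\Sym^{k-2}H\;,
\]
the identification being by the real part. For a point $b:\Spec F\to B$, with $F$ finite over $\Q_p$, let $H$ be the rational $\ell$-adic Tate module of $\Eh_b$, where $\ell\ne p$. The $\ell$-adic realization gives
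\[
r_b:\HH_k(\Eh)\longrightarrow H^1(F,\Sym^{k-2}H(1))\;.
\]
Suppose that $\Eh_b$ is a Tate curve $\mathbb{G}_m/q^\Z$. Then $H$ has the quotient $\Q_\ell$, generated by a system of roots of $q$, and we get
\[
\res:H^1(F,\Sym^{k-2}H(1))\longrightarrow H^1(F,\Q_\ell(1))\xrightarrow{\;\ord\;}\Q_\ell\;.
\]
For a point $z$ of the Tate curve, let $t(z)\in[0,1)$ be the fractional part of $\ord(z)/\ord(q)$.
\end{punkt}

\begin{punkt}\label{main}
Let $V:=\Eh(B)\otimes\Q$, and let $\overline s\in V$ be the class of a section $s$. As before, $\Lh:=\Q[\tE(B)]$, and $\Lh_1$ is its image in $V$.

{\bf Definition:} An {\it Eisenstein symbol} on $\Eh$ is a sequence of homomorphisms $\varphi_k:\ker(d_k)\to\HH_k(\Eh)$, $k\ge2$, where inductively
\[
d_k:\Lh\longrightarrow\Lh_{k-1}\otimes V\;,\quad\{s\}\longmapsto\{s\}_{k-1}\otimes\overline s\;,\qquad\Lh_k:=\Lh/\ker(\varphi_k)\;.
\]
Fix a base $B_\circ$, and let $\Cov(B_\circ)$ be the category of connected finite \'etale $B_\circ$-schemes. For $B_\circ=\Spec\Q$, it consists of the spectra of all number fields.

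{\bf Theorem:} There are Eisenstein symbols on all elliptic curves $\Eh$ over all $B\in\Cov(B_\circ)$, with the following properties. In c)--f), $S=\sum n_s\{s\}$ is an element of $\ker(d_k)$.

a) The $d_k$ and $\varphi_k$ commute with base change along morphisms of $\Cov(B_\circ)$.

b) Let $\psi:\Eh_1\to\Eh_2$ be an isogeny whose kernel is a disjoint union of sections. For $s_\alpha\in(\Eh_1-\ker\psi)(B)$ and $n_\alpha\in\Q$, put
\[
S':=\sum_\alpha n_\alpha\sum_{t\in\ker\psi}\{s_\alpha+t\}\;,\qquad S'':=\sum_\alpha n_\alpha\{\psi(s_\alpha)\}\;.
\]
Then $d_kS'=0$ if and only if $d_kS''=0$, and in this case $\psi_*\varphi_k(S')=\varphi_k(S'')$. If $\psi=[n]$, then $\{ns_\alpha\}_k=n^{k-2}\sum_t\{s_\alpha+t\}_k$ in $\Lh_k$.

c) For every complex point $b$ of $B$,
\[
r_b(\varphi_k(S))=\pm\sum n_s\,G_k(s(b))\;.
\]

d) Let $k\ge3$, and let $b$ be a $p$-adic point. If $\Eh_b$ has potentially good reduction, then the target of $r_b$ is zero. If $\Eh_b=\mathbb{G}_m/q^\Z$, then $\res$ is injective, and
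\[
\res\, r_b(\varphi_k(S))=\pm\frac{k-1}{k!}\ord(q)\sum n_s\,B_k\big(t(s(b))\big)\;.
\]

e) Let $k\ge3$, and let $B$ be the spectrum of a number field. Then $\varphi_k(S)$ lies in the integral part of motivic cohomology if and only if
\[
\sum n_s\,B_k(t_{\mathfrak p}(s))=0
\]
for every prime $\mathfrak p$ of potentially multiplicative reduction. Here $t_{\mathfrak p}$ is computed over a finite extension of the completion over which $\Eh$ is a Tate curve.

f) There are subspaces $J_k(\Eh)\subset\HH_k(\Eh)$, independent of all choices and killed by all $r_b$, with the following property. Let $f:B'\to B$ be any morphism of bases, and equip $\Eh$ and $f^*\Eh$ with any symbols produced by our construction. If $d_kf^*S=0$, then
\[
f^*\varphi_k(S)\equiv\varphi_k(f^*S)\mod J_k(f^*\Eh)\;.
\]
If $H^0(B',\Sym^m\Hh(1))=0$ for $1\le m\le k-3$, then $d_kf^*S=0$ holds automatically, and $J_k(f^*\Eh)=0$.

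\medskip
{\bf Remark:} The last condition is empty for $k\le3$. So $\varphi_2$ and $\varphi_3$ are canonical and commute with every base change. We show in \ref{72} that $\varphi_2$ is, up to sign, the map of \cite{W2}, Theorem 3.2.
\end{punkt}

\begin{punkt}\label{33}
We now introduce a $V$-complex of sheaves. Put $Q_0:=\Q$, and for $k\ge1$,
\[
Q_k:=\big[\,\uE\otimes\Lambda^{k-1}\uE\longrightarrow\Lambda^k\uE\,\big]\;,\quad e\otimes\alpha\longmapsto e\wedge\alpha\;,
\]
placed in degrees $k-1$ and $k$. An element $v\in V$ acts by $\alpha\mapsto v\wedge\alpha$ on the second term and on $Q_0$, and by $e\otimes\alpha\mapsto e\otimes(v\wedge\alpha)$ on the first term. The relations of \ref{21} hold.

{\bf Lemma:} In $\DA(B)$, we have $Q_1=0$, and $Q_k\cong\Sym^{k-2}\Hh(1)[1]$ for $k\ge2$.

{\bf Proof:} The differential of $Q_1$ is the identity. For $k\ge2$, exactness of the Koszul complex shows that $Q_k$ is quasi-isomorphic to
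\[
\Sym^k\uE\longrightarrow\ldots\longrightarrow\Sym^3\uE\otimes\Lambda^{k-3}\uE\longrightarrow\Sym^2\uE\otimes\Lambda^{k-2}\uE\;,
\]
the last term being in degree $k-1$. Now apply (B) and (C). \ende

\medskip
We identify $H^0(B,Q_k)$ with $\HH_k(\Eh)$ in this way. An isogeny $\psi$ induces an isomorphism $\psi_\#$ of the complexes $Q_k$. On $\HH_k$, we have $\psi_\#=\deg(\psi)\cdot\psi_*$, and $[n]_\#=n^k$ on $Q_k$.

Let $\Ph_k(v)$ be the complex of sheaves defined like $P_k(v)$ in \ref{21}. For a linear map $W\to V$ with $W$ of finite dimension, define $\Ch_k(W):=\bigoplus_jQ_{k-j}\otimes\Sym^jW$ like $C_k$. The map $\theta_v$ identifies $\Ph_k(v)$ with $\Ch_k(\Q)$, where $1\in\Q$ is mapped to $v$. By (A), all these complexes are compatible with base change in $\DA$.

Let $\Kh_W$ be the complex $[W\to\uE]$ in degrees $0$ and $1$. Writing out its symmetric powers, one finds that $\Ch_k(W)$ is the cone of
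\[
\mult:\Hh\otimes\Sym^{k-1}\Kh_W\longrightarrow\Sym^k\Kh_W\;.
\]
\end{punkt}

\begin{punkt}\label{34}
Fix a prime $a$ invertible on $B$. For $X\in\DA(B)$, let $\tr_a$ be the endomorphism of $H^i(\tE,\pi^*X)$ given by restriction to $\Eh-\Eh[a]$, followed by the trace along the finite \'etale map $[a]:\Eh-\Eh[a]\to\tE$.

{\bf Lemma:} $(\tr_a-a)(\tr_a-a^2)=0$.

{\bf Proof:} By (B), $H^i(\Eh,\pi^*X)$ is the sum of the groups $\Hom(\Sym^j\uE,X[i])$, $0\le j\le2$. On these, $[a]^*=a^j$. Since $[a]_*[a]^*=a^2$, we get $[a]_*=a^{2-j}$. By (C), $\pi_*$ maps the summand $j=2$ isomorphically to $H^{i-2}(B,X(-1))$. The Gysin map of the zero section is a right inverse of $\pi_*$, and its image is fixed by $[a]_*$. It is therefore an isomorphism onto the summand $j=2$, for every $i$. By the localization sequence, $H^i(\tE,\pi^*X)$ is the quotient by this summand, and $[a]_*$ induces $\tr_a$. \ende
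\end{punkt}

\begin{punkt}\label{35}
Over the base $\tE$, the pullback of $\Eh$ has the tautological section $\Delta$. An \'etale isogeny $\psi:\Eh_1\to\Eh_2$ induces $\psi_\#:\Ph_k(\Delta_1)\to\psi^*\Ph_k(\Delta_2)$ on $\Eh_1-\ker\psi$. Restricting, applying $\psi_\#$ and taking the trace, we get
\[
T_\psi:H^i(\tE_1,\Ph_k(\Delta_1))\longrightarrow H^i(\tE_2,\Ph_k(\Delta_2))\;.
\]
These maps are compatible with composition and with base change.

{\bf Proposition:} There is a unique $\pol_k\in H^0(\tE,\Ph_k(\Delta))$ which maps to $1\in H^0(\tE,Q_0)$ and satisfies $T_{[a]}\pol_k=a^2\pol_k$. It does not depend on $a$, and is compatible with base change and with the maps $\Ph_k\to\Ph_{k-1}$. For every \'etale isogeny $\psi$, we have $T_\psi\pol_k=\deg(\psi)\cdot\pol_k$.

{\bf Proof:} The kernel $\Ph^+$ of $\Ph_k(\Delta)\to Q_0$ is a successive extension of $Q_1,\ldots,Q_k$, and $Q_1$ is acyclic. On $H^*(\tE,Q_j)$, the operator $T:=T_{[a]}$ equals $a^j\tr_a$. By \ref{34}, $T$ is annihilated on $H^*(\tE,\Ph^+)$ by
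\[
\prod_{j=2}^k(T-a^{j+1})(T-a^{j+2})\;.
\]
So $T-a^2$ is invertible on these groups and on their $T$-stable subquotients. On the other hand, $T\,1=a^2$. Existence and uniqueness now follow from the long exact sequence. The compatibilities follow from uniqueness. For the last one, note that $T_\psi$ commutes with $T$, and that $T_\psi1=\deg(\psi)$. Taking $\psi=[a']$ gives independence of $a$. \ende

\medskip
For $s\in\tE(B)$, we thus get
\[
\pol(s):=(s^*\pol_k)_k\in\varprojlim_kH^0(B,\Ph_k(\overline s))\;.
\]
Let $\psi$ be as in \ref{main} b), and $s$ disjoint from its kernel. The fibre of $\psi$ over $\psi(s)$ consists of the sections $s+t$, which all have the class $\overline s$. Hence
\begin{equation}\label{norm}
\psi_\#\sum_{t\in\ker\psi}\pol(s+t)=\deg(\psi)\cdot\pol(\psi(s))\;.
\end{equation}
\end{punkt}

\section{Construction of the Eisenstein symbol}

\begin{punkt}\label{41}
In order to apply section 2, we need cochains. There is a $\Q$-linear dg functor $R$ from bounded complexes of sheaves on $B_\circ$ to complexes of vector spaces, with natural isomorphisms $H^iR(X)=H^i(B_\circ,X)$. Indeed, $\DA(B_\circ)$ is the Verdier quotient of the homotopy category of the dg category of spectra of complexes of sheaves by the stably acyclic objects. The dg quotient of Drinfeld has this Verdier quotient as its homotopy category (\cite{D}, 3.1 and Theorem 3.4). We let $R(X)$ be the complex of morphisms from $\Q$ to the suspension spectrum of $X$ in the dg quotient. (Only a set of complexes $X$ will occur, so one may work in a small subcategory.)

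For $f:B\to B_\circ$ in $\Cov(B_\circ)$, the functor $f_*$ on sheaves is exact, and $H^i(B_\circ,f_*X)=H^i(B,X)$. For an elliptic curve $\Eh/B$, put
\[
M_k:=R(f_*Q_k)\;.
\]
This is a $V$-complex. Since dg functors commute with finite twisted sums, we have
\[
H^i(M_k)=H^i(B,Q_k)\;,\qquad H^i(P_k(v))=H^i(B,\Ph_k(v))\;,
\]
and $H^i(C_k)=\varinjlim_WH^i(B,\Ch_k(W))$. In particular, $\pol(s)\in Y(\overline s)$.

The $M_k$ are strictly functorial for isogenies and for morphisms in $\Cov(B_\circ)$. If $B'\to B$ is Galois, then $M_k(\Eh)$ is the complex of invariants in $M_k(\Eh_{B'})$. This holds because $R$ is linear, and so commutes with the averaging projector.
\end{punkt}

\begin{punkt}\label{42}
{\bf Proposition:} One can choose gauges $N(\Eh)$, and linear sections $\sigma_v:Y(v)\to Z(v)$ of the maps in \ref{22}, for all $B\in\Cov(B_\circ)$, all $\Eh/B$ and all $v\in V$, compatibly with isogenies and with morphisms in $\Cov(B_\circ)$.

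{\bf Proof:} Let $\widehat B$ be a universal pro-\'etale covering of $B_\circ$, with group $\Pi$. Consider the groupoid of elliptic curves over $\widehat B$, a morphism from $E$ to $E'$ being an element $\tau\in\Pi$ together with a quasi-isogeny $\tau^*E\to E'$. Each such curve has a model at a finite level. By passing to the direct limit over the finite levels, $V$ and $M_k$ become functors on this groupoid.

Fix one object $E$ in each isomorphism class. Let $G$ be its automorphism group, and $\mathbb D:=\End(E)\otimes\Q$, a division algebra of finite dimension. The kernel of $G\to\Pi$ is $\mathbb D^*$. A model of $E$ and of its endomorphisms at a finite level gives a subgroup $G_0\subset G$ which commutes with $\mathbb D^*$ and maps isomorphically to an open subgroup of $\Pi$. Thus $G_0\mathbb D^*$ has finite index in $G$.

The group $G_0$ acts on $M_k^0$ with open stabilizers. The terms of $Q_k$ are direct summands of $\uE^{\otimes k}$, and both they and the differential are defined by elements of $\Q[\mathfrak S_k]$. As $R$ is linear, $\mathbb D^*$ acts on $M_k$ through the algebra $(\mathbb D^{\otimes k})^{\mathfrak S_k}$. This algebra is semisimple, and is spanned by the image of $\mathbb D^*$. Therefore $M_k^0$ is a semisimple representation of $G_0\mathbb D^*$. Averaging a projector over the finitely many cosets, we find a $G$-stable complement $N_k$ of $dM_k^{-1}$. Transport it to all curves isomorphic to $E$ in the groupoid.

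For $\Eh/B$, choose a $B_\circ$-morphism $\widehat B\to B$, and let $N_k(\Eh)$ be the space of invariants of $N_k$ under $\operatorname{Aut}(\widehat B/B)$. It is a gauge, since taking invariants is exact. Two choices of $\widehat B\to B$ differ by an element of $\Pi$. So these gauges are well defined, and have the required compatibilities.

Next consider the groupoid of pairs $(E,v)$. The direct limits of the $Z(v)$ and of the $Y(v)$ over the finite levels are functors on it, and $Z(v)\to Y(v)$ is surjective by \ref{22}. If $v=0$, this map is bijective, and we take its inverse. If $v\ne0$, then the stabilizer $G_v$ meets $\mathbb D^*$ trivially, so it embeds into $\Pi$. It contains an open subgroup of $G_0$, necessarily of finite index, and this subgroup acts on $Z(v)$ with open stabilizers. By averaging again, there is a $G_v$-equivariant section. We transport it, and take invariants as before. The result is a section at each finite level, because the transition maps of the $Y(v)$ are injective. \ende
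\end{punkt}

\begin{punkt}\label{43}
We apply \ref{23} to $\Sigma:=\tE(B)$ and
\[
p(s):=\sigma_{\overline s}(\pol(s))\in Z(\overline s)\;.
\]
For every $s$, the component $p_0(s)$ is the unique cocycle in $N_0$ representing $1$. So $\ker(d_1)$ is the kernel of $\Lh\to V$. Since $H^0(M_1)=0$, Proposition \ref{23} shows that $\Lh_1$ is the image of $\Lh$ in $V$. For $k\ge2$, we have $H^0(M_k)=\HH_k(\Eh)$, and the same proposition gives:

{\bf Theorem:} The maps $\varphi_k$ of \ref{23} form an Eisenstein symbol on $\Eh$. They satisfy \ref{main} a) and b).

{\bf Proof:} It remains to check a) and b). Part a) follows from \ref{35} and \ref{42}. The sections $\sigma_v$ are linear and commute with $\psi_\#$, so (\ref{norm}) holds with $p$ in place of $\pol$. Applying $\theta$, we get
\begin{equation}\label{dist}
\psi_\#\sum_{t\in\ker\psi}\{s+t\}_k=\deg(\psi)\cdot\{\psi(s)\}_k\quad\text{in }C_k\;.
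\end{equation}
Here $\psi_\#$ is an isomorphism on $C_k$ and commutes with $\delta$. It equals $\deg(\psi)\cdot\psi_*$ on $\HH_k$, and $[n]_\#=n^k$ on $C_k$. This proves b). \ende
\end{punkt}

\section{The regulator at infinite places}

\begin{punkt}\label{51}
Paragraphs \ref{51} and \ref{52} apply to both regulators. Let $E$ be an elliptic curve over $F$, where $F$ is $\C$ or a $p$-adic field. We use the Hodge realization of \cite{T}, with scalars extended to $\R$, or the $\ell$-adic realization of \cite{A}. Both are triangulated tensor functors commuting with pullbacks. Over $F$, we write $\mathbf 1$ for the unit object, and $\Ext^1$ for extensions of real mixed Hodge structures or of Galois representations. In both cases,
\[
\Hom(\mathbf 1,H)=\Ext^1(\mathbf 1,H)=0\;.
\]
In the first case, this holds because $H$ has weight $-1$. In the second, $H^0(F,H)=0$; hence $H^2(F,H)=0$ by local duality, and the Euler characteristic is zero.

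The realization $K_W$ of $\Kh_W$ is an extension of $W\otimes\mathbf 1$ by $H$. It therefore has a unique retraction $\rho:K_W\to H$. Using the description of $\Ch_k(W)$ as a cone, we get for $k\ge2$ a map
\begin{align*}
H^0(F,\Ch_k(W))&\longrightarrow\Ext^1(\mathbf 1,H\otimes\Sym^{k-1}K_W)\\
&\stackrel{\rho}{\longrightarrow}\Ext^1(\mathbf 1,H\otimes\Sym^{k-1}H)\longrightarrow\Ext^1(\mathbf 1,\Sym^{k-2}H(1))\;.
\end{align*}
The last arrow comes from $H\otimes\Sym^{k-1}H=\Sym^kH\oplus\Sym^{k-2}H(1)$. This map is natural in $W$, and for $W=0$ it is the regulator, up to a sign which we absorb. In the limit, it gives a map $r$ on $H^0(C_k)$. For $z\in\widetilde E(F)$, define
\[
\lambda_k(z):=r([\{z\}]_k)\;.
\]
The class $[\{z\}]_k$ of \ref{24} is the image of $z^*\pol_k$. So it involves no choices, and commutes with arbitrary base change. From \ref{24} and (\ref{dist}), we conclude:

{\bf Lemma:} For $b:\Spec F\to B$ and $S=\sum n_s\{s\}\in\ker(d_k)$, we have $r_b(J_k)=0$ and
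\[
r_b(\varphi_k(S))=\sum n_s\lambda_k(s(b))\;.
\]
The function $\lambda_k$ is compatible with finite extensions of $F$. If $E[n]\subset E(F)$ and $nz\ne0$, then
\begin{equation}\label{lam}
\lambda_k(nz)=n^{k-2}\sum_{nt=0}\lambda_k(z+t)\;.
\end{equation}
\end{punkt}

\begin{punkt}\label{52}
Let us describe $\lambda_k$ in terms of local systems on $\widetilde E$. The complex $\Kh:=[\Q\stackrel{\Delta}{\to}\uE]$ realizes to an extension
\[
0\longrightarrow H\longrightarrow K\longrightarrow\mathbf 1\longrightarrow0\;.
\]
Its class comes from the projection of the motive of $E$ to $\uE$, so $K$ is the Kummer extension of the tautological point, up to sign. Changing the identification of $H$ by $-1$ multiplies $\lambda_k$ by $(-1)^k$, and we use this freedom below. Put $L^k:=\Sym^kK$.

Let $\Kh^{k,+}$ be the kernel of $\Sym^k\Kh\to\Q$. There is an exact sequence
\[
0\longrightarrow\Kh^{k,+}\longrightarrow\Ph_k(\Delta)\longrightarrow\Q\oplus(\Hh\otimes\Sym^{k-1}\Kh)[1]\longrightarrow0\;.
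\]
The image $(1,\kappa)$ of $\pol_k$ has trivial boundary. This means that $\mult_*\kappa$ is, up to sign, the class of $\Sym^k\Kh$ as an extension of $\Q$ by $\Kh^{k,+}$. Hence $\pm\kappa$ realizes to an extension, of variations of mixed Hodge structure or of lisse sheaves,
\[
0\longrightarrow H\otimes L^{k-1}\longrightarrow\Vh\longrightarrow\mathbf 1\longrightarrow0\;,
\]
with a morphism $\mu:\Vh\to L^k$ which extends $\mult$ and induces the identity on $\mathbf 1$.

Let $x,y$ be a basis of $H$, and $w$ a lift of $1$ to $K$. By the {\it expansion with respect to $w$}, we mean the identification of $L^k$ with the polynomials in $x,y$ modulo terms of degree $>k$, in which $\alpha\cdot w^{[k-\deg\alpha]}$ corresponds to $\alpha$. In this expansion, $(w+h)^{[k]}$ corresponds to $\exp(h)$, for $h\in H$. Write
\[
\xi:=x\otimes1\;,\quad\eta:=y\otimes1\;,\quad\eps:=\xi y-\eta x\quad\in H\otimes L^{k-1}\;.
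\]
Then $\mu$ is surjective, with kernel $\eps L^{k-2}\cong\Lambda^2H\otimes L^{k-2}$. Under (C), the generator of the Tate twist corresponds to $\pm(\gamma_1\otimes\gamma_2-\gamma_2\otimes\gamma_1)$, for a symplectic basis $\gamma_1,\gamma_2$ of $H$.

At a point $z$, let $w$ be the lift killed by $\rho$. Then $\mu^{-1}(\mathbf 1\cdot w^{[k]})$ is an extension of $\mathbf 1$ by $\bigoplus_{j\le k-2}\eps\Sym^jH$, whose push-out to $H\otimes L^{k-1}_z$ is $\Vh_z$. By the definition of $\lambda_k$, its top component is $\pm\lambda_k(z)$. As the $\pol_k$ form a projective system, its component of degree $j$ is $\pm\lambda_{j+2}(z)$.
\end{punkt}

\begin{punkt}\label{53}
Now let $F=\C$, and use the notation of \ref{11}.

{\bf Proposition:} $\lambda_k=\pm G_k$.

{\bf Proof:} The canonical lifts $w$ form the unique real $C^\infty$-section of $\Fh^0K$ above $1$. The form $\nu:=\nabla w$ is real and closed, and its $(0,1)$-part lies in $\Fh^0H=\C y$. Thus $\nu=x\omega+y\overline\omega$ with $\omega$ holomorphic. The monodromy of $K$ shows that we may take $\omega=dz$. In the expansion with respect to $w$, the Hodge filtration and the real structure of $L^k$ are constant, and $\nabla=d+\nu$.

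Since $\eps$ has type $(-1,-1)$, we have $\Fh^0(\eps L^{k-2})=0$. So there is a unique $C^\infty$-section $e$ of $\Fh^0\Vh$ with $\mu(e)=1$. From $\mu(\nabla e)=\nu$, we get
\[
\nabla e=\xi\,dz+\eta\,d\overline z+\eps f\,dz
\]
for a function $f$ with values in $L^{k-2}$. There is no term $\eps f'\,d\overline z$, because $\eta$ and the $(0,1)$-part of $\nabla e$ lie in $\Fh^0$. Now
\[
0=\nabla^2e=-\eps\,\big(1+(\partial_{\overline z}+y)f\big)\,dz\wedge d\overline z\;.
\]
Write $e-\overline e=\eps g$. As $\overline\eps=-\eps$, the function $g$ is real, and
\[
\nabla(\eps g)=\eps(f\,dz+\overline f\,d\overline z)\;.
\]
Hence $f=(\partial_z+x)g$, and $g$ satisfies \ref{12} i).

The extension $\mu^{-1}(\R\cdot1)$ has the Hodge lift $e$ and the real lift $(e+\overline e)/2$. Its class is therefore $\pm\eps g/2$. For a basis $\gamma_1,\gamma_2$ of $\Gamma$, we have $\gamma_1\otimes\gamma_2-\gamma_2\otimes\gamma_1=\pm2iA\eps$, so $\eps$ corresponds to $\pm c\in\R(1)\otimes\C$. By \ref{52}, $\lambda_{j+2}=\pm\frac c2g_j$. Now (\ref{lam}) gives \ref{12} ii), and Lemma \ref{12} finishes the proof. \ende
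\end{punkt}

\section{The regulator at finite places}

\begin{punkt}\label{61}
Let $E=\mathbb G_m/q^\Z$ over the $p$-adic field $F$. Extend $\ord$ to $\overline F$, normalized by $\ord(q)=1$. Let $x\in H$ be a generator of $\Z_\ell(1)$, and let $y\in H$ be given by a system of roots of $q$. Then $\eps$ corresponds to $\pm x\in\Q_\ell(1)$.

An element $\sigma$ of an inertia group acts on a unipotent representation by $\exp(\tau(\sigma)\Theta)$, where $\sigma\mapsto\tau(\sigma)x$ is the Kummer cocycle of $q$. We have $\Theta x=0$ and $\Theta y=x$.

Let $z\in\widetilde E(\overline F)$, let $w\in K_z$ be {\it any} lift of $1$ killed by $\Theta$, and choose $e\in\Vh_z$ with $\mu(e)=w^{[k]}$. Then $\Theta e=\eps g$ for some $g\in L_z^{k-2}$. Let $P(z)$ be the coefficient of $y^{k-2}$ in the expansion of $g$ with respect to $w$.

{\bf Lemma:} $P(z)$ does not depend on $w$ and $e$. It equals $\pm\res\lambda_k(z)$.

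{\bf Proof:} In this expansion, $\Theta$ acts on $L_z^{k-2}$ by $x\partial_y$. So changing $e$ does not change $g$ modulo $x$. Any other choice of $w$ is of the form $w+ux$, $u\in\Q_\ell$. We may then replace $e$ by $e+\xi(\exp(ux)-1)/x$, which leaves $\Theta e$ unchanged. The expansion of $g$ is multiplied by $\exp(-ux)$, which is $1$ modulo $x$. For the canonical $w$, the second claim follows from \ref{52} and the definition of $\res$. \ende
\end{punkt}

\begin{punkt}\label{62}
{\bf Proposition:} If $t(z)\ne0$, then $P(z)=\frac{k-1}{k!}B_k(t(z))$.

{\bf Proof:} Let $O$ be the completed strict henselization of the ring of integers of $F$, and $\varpi$ a uniformizer, so that $q$ is a unit times $\varpi^m$. Put
\[
\Oh:=O[[u_1,u_2]]/(u_1u_2-\varpi)\;,\qquad U:=\Spec\Oh[1/\varpi]\;.
\]
Both $u_1^m$ and $q/u_1^m$ lie in the maximal ideal of $\Oh$. Hence Tate's series (\cite{Si}, V.3), evaluated at $u_1^m$, define a morphism $U\to\widetilde E$. Every point $z$ with $0<\ord(z)<1$ lifts to a point of $U$ over a finite extension of $O[1/\varpi]$.

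The ring $\Oh$ is regular and strictly local, and $U$ is the complement of the normal crossing divisor $u_1u_2=0$. By Abhyankar's lemma (\cite{SGA}, XIII, 5.3), the maximal pro-$\ell$ covering of $U$ is generated by roots of $u_1$ and $u_2$. Our sheaves are unipotent on $U$. They are thus given by vector spaces with commuting nilpotent operators $\Theta_0$ and $\Theta_1$, dual to the Kummer classes of $q$ and $u_1^m$. At a point with $\ord(z)=t$, we have
\[
\Theta=\Theta_0+t\Theta_1\;.
\]
On $H$, we have $\Theta_0y=x$ and $\Theta_1=0$. A system of roots of $u_1^m$ gives a lift $w_0\in K$ of $1$ with $\Theta_0w_0=0$ and $\Theta_1w_0=x$. In the expansion with respect to $w_0$, the operators on $L^k$ are $\Theta_0=x\partial_y$ and $\Theta_1=x$.

Choose $e_0\in\Vh$ with $\mu(e_0)=1$. Applying $\mu$, we see that
\[
\Theta_0e_0=\eps\alpha\;,\qquad\Theta_1e_0=\xi+\eps\beta\;,
\]
where the polynomials $\alpha$ and $\beta$ do not depend on $t$. In \ref{61}, we may take
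\[
w:=w_0-ty\;,\qquad e:=e_0+\eta\phi\;,\qquad\phi:=(\exp(-ty)-1)/y\;.
\]
Using $\Theta_0\eta=\xi$ and $y(\partial_y\phi+t\phi)=-(t+\phi)$, we compute
\begin{align*}
\Theta e&=\eps(\alpha+t\beta)+\xi(t+\phi)+\eta x(\partial_y\phi+t\phi)\\
&=\eps\Big(\alpha+t\beta+\frac{t+\phi}{y}\Big)\;.
\end{align*}
To pass to the expansion with respect to $w$, we multiply by $\exp(ty)$. So $P(z)$ is the coefficient of $y^{k-2}$ in
\[
\exp(ty)(\alpha+t\beta)+\frac{1-\exp(ty)+ty\exp(ty)}{y^2}\;.
\]
This is a polynomial $P(t)$ of degree $k$, with leading coefficient $\frac{1}{(k-1)!}-\frac1{k!}=\frac{k-1}{k!}$.

Relation (\ref{lam}) for $n=2$ gives
\[
P(2t)=2^{k-1}\big(P(t)+P(t+\tfrac12)\big)
\]
for rational $t$ with $0<t<\frac12$, hence identically. Comparison of leading terms shows that every non-zero polynomial solution of this equation has degree $k$. So the solutions form a line, and $B_k$ is one of them. \ende
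\end{punkt}

\begin{punkt}\label{63}
{\bf Proposition:} For $k\ge3$, the formula of \ref{62} also holds if $t(z)=0$.

{\bf Proof:} Represent $z$ by a unit in a finite extension of $F$, and let $F'$ be the maximal unramified extension of the latter. For units $u\ne1$ of $F'$, put
\[
h(u):=P(u)-\tfrac{k-1}{k!}B_k(0)\;.
\]
The $\ell$-division points of $u$ are the $u'q^{j/\ell}$, where $u'^{\,\ell}=u$ and $0\le j<\ell$. The $u'$ are again units $\ne1$ of $F'$. We have $B_k(0)=\ell^{k-1}\sum_jB_k(j/\ell)$. Hence (\ref{lam}) and \ref{62} give
\[
h(u)=\ell^{k-2}\sum_{u'^{\,\ell}=u}h(u')\;.
\]
As $k\ge3$, it suffices to show that $h$ is $\ell$-adically bounded.

Fix a lisse $\Z_\ell$-lattice in $\Vh$. In $K$, take the lattice given by the division points. The $\ell$-power roots of $u$ lie in $F'$. They define an invariant lift $w$ such that $x,y,w$ is a basis of the lattice in $K_u$. So $e$ can be chosen in a multiple of the lattice of $\Vh$ which does not depend on $u$. Fix $\sigma\in\operatorname{Gal}(\overline F/F')$ with $\tau(\sigma)\ne0$. Then $(\sigma-1)e=\eps g'$, where the coefficients of $g'$ are bounded independently of $u$. Since $g'\equiv\tau(\sigma)g$ modulo $x$, the function $P$ is bounded. \ende
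\end{punkt}

\section{Proof of Theorem \ref{main}}

\begin{punkt}\label{71}
We collect the results.

{\bf Proof of Theorem \ref{main}:} Existence, a) and b) are Theorem \ref{43}. Part c) follows from \ref{51} and \ref{53}.

For d), assume first that the reduction is potentially good. Then $\Sym^{k-2}H(1)$ has weight $-k$, and its Tate dual has weight $k-2\ne0$. So $H^0$ and $H^2$ vanish, and hence so does $H^1$. For a Tate curve, the graded pieces of $\Sym^{k-2}H(1)$ are $\Q_\ell(1),\ldots,\Q_\ell(k-1)$. We have $H^1(F,\Q_\ell(j))=0$ for $j\ge2$, and $\ord$ is injective on $H^1(F,\Q_\ell(1))$. Thus $\res$ is injective. The formula follows from \ref{51} and \ref{61}--\ref{63}.

For e), we use a theorem of Scholl (\cite{Sch}, Theorem 1.1). Let $M$ be a submotive of a product of $d$ smooth projective curves over a number field, and let $n\ge d$ and $0<i\le2n-1$. Then a class in $H^i_\Mh(M,n)$ is integral if and only if, for all $\ell$, its $\ell$-adic Abel--Jacobi image is unramified at all primes not dividing $\ell$. We apply this with $d=k-2$ and $i=n=k-1$. Being unramified can be tested after a finite extension of the local field. For a Tate curve, $\res$ vanishes on unramified classes. So by d), the class of $\varphi_k(S)$ is unramified at $\mathfrak p$ if the reduction is potentially good, and otherwise if and only if the Bernoulli sum is zero.

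For f), let $J_k(\Eh)$ be the space of \ref{24}. It is the kernel of
\[
H^0(B,Q_k)\longrightarrow\varinjlim_WH^0(B,\Ch_k(W))\;,
\]
so it involves no choices. It is killed by the $r_b$, by \ref{51}. The congruence holds because $f^*[S]_k=[f^*S]_k$.

On $B'$, the group $H^{-1}(B',Q_j)$ is zero for $j\le1$. For $j\ge2$, it equals $H^0(B',\Sym^{j-2}\Hh(1))$, which is zero for $j=2$ since $B'$ is regular. Under the hypothesis of f), \ref{24} therefore gives $J_j(f^*\Eh)=0$ for all $j\le k$. Now $f^*$ induces a map on $\Lh_1$. If it induces a map on $\Lh_{j-1}$, with $j\le k$, then it preserves $\ker(d_j)$. By the congruence, it then commutes with $\varphi_j$, and so induces a map on $\Lh_j$. The claim follows by induction. \ende
\end{punkt}

\begin{punkt}\label{72}
Finally, let $B$ be smooth, separated and of finite type over a field of characteristic $0$. We have $\HH_2(\Eh)=\Gamma(B,\Oh_B^*)\otimes\Q$, and $d_2\{s\}=s\otimes s$.

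{\bf Proposition:} Up to sign, $\varphi_2$ is the map $\varphi$ of \cite{W2}, Theorem 3.2.

{\bf Proof:} Both maps commute with all base changes, and we may shrink $B$. By \cite{W2}, Proposition 7.1 (the first statement of its section 7), it suffices to compare them on the elements
\[
\{t\}\;,\quad\{s\}-\{s-t\}\;,\quad\{ns\}-n^2\{s\}\;,\quad\{s+s'\}+\{s-s'\}-2\{s\}-2\{s'\}\;,
\]
with $t$ torsion. Locally on $B$, each of these is pulled back from an open subset of the space of Weierstra{\ss} equations with one point of a given exact order and at most two further points. This space is a smooth and geometrically connected $\Q$-variety. By \ref{main} c) and \cite{W2}, Theorem 3.2 c), the two units on it have the same absolute value at all complex points, for the appropriate sign. Their quotient is therefore a constant in $\Q^*\otimes\Q$ of absolute value $1$, hence trivial. \ende
\end{punkt}

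\end{document}
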